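\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,amsmath}

\theoremstyle{plain}
\newtheorem*{mainthm}{Main Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\NN}{{\mathbb N}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\OO}{{\mathcal O}}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\gin}{gin}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\Hom}{Hom}

\title{A structure theorem for prime Cartwright-Sturmfels ideals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, in characteristic zero, a prime Cartwright-Sturmfels ideal either splits along a partition of the blocks of variables, up to an error of height one, or is obtained from the ideal of $2$-minors of a generic matrix by eliminating linear forms. Geometrically, a multiplicity-free subvariety of a product of projective spaces is a product, a bilinear divisor in a product, or a multiview variety. We also extend to arbitrary varieties the Esterov-Gusev theorem on irreducible polynomial systems with a single solution.
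\end{abstract}

\maketitle

\section*{Introduction}

The purpose of this paper is to prove a converse to the results of Conca, De Negri and Gorla \cite{CDG1} on minors of multigraded matrices. They call a multigraded ideal Cartwright-Sturmfels if its generic initial ideal is radical. Such an ideal has a universal Gr\"obner basis of multilinear forms, and all its initial ideals are radical. They show that the class is closed under linear sections and elimination, and that it contains the ideals of $2$-minors and of maximal minors of row or column graded matrices. By a theorem of Brion \cite{B}, its relevant prime members are exactly the ideals of the multiplicity-free subvarieties of products of projective spaces.

Many examples are now known, see \cite{CDG2} and \cite[Section 2]{La}, and the natural problem is to find them all. Every irreducible multilinear form generates such an ideal, so one has to allow for arbitrary equations in height one. We show that every prime Cartwright-Sturmfels ideal which does not split up to height one is determinantal.

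\bigskip

Let $K$ be an algebraically closed field of characteristic $0$, let $E=\{1,\dots,v\}$, and let $S=K[x_{ij}]$ be graded by $\deg x_{ij}=e_i\in\ZZ^v$. For $T\subseteq E$ let $S_T$ be the subring generated by the $x_{ij}$ with $i\in T$. A multigraded prime is relevant if it contains none of the spaces $S_{e_i}$. A matrix is row graded if its $i$-th row has entries in $S_{e_i}$.

\begin{mainthm}
Let $P\subset S$ be a relevant prime Cartwright-Sturmfels ideal and set $r=\dim S/P-v$. Assume that
$$\hgt P\ \geq\ \hgt(P\cap S_T)+\hgt(P\cap S_{E\setminus T})+2\qquad\text{for all }\ \emptyset\neq T\subsetneq E.$$
Then:
\begin{enumerate}
\item There are linear forms $\ell_{ij}\in K[y_0,\dots,y_r]$ such that $P$ is the kernel of
$$S\longrightarrow K[y_0,\dots,y_r,t_1,\dots,t_v],\qquad x_{ij}\mapsto t_i\ell_{ij}.$$
They are unique up to a linear change of the $y$'s and a rescaling of the $t$'s.
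\item If $P$ contains no linear form, then it is identified with $I_2(Z)\cap K[U_1,\dots,U_v]$. Here $Z$ is a $v\times(r+1)$ matrix of variables and $U_i$ is a subspace of the span of its $i$-th row.
\item $P$ is a minimal prime of the ideal of maximal minors of a row graded matrix of size $v\times(\hgt P+v-1)$.
\end{enumerate}
\end{mainthm}

In geometric terms, $P$ defines a subvariety $X$ of a product of $v$ projective spaces. Let $X_T$ be its projection to the factors in $T$. The hypothesis is that $X$ has codimension at least $2$ in every product $X_T\times X_{E\setminus T}$, a condition which can be read off from the multidegrees. The conclusion is that $X$ is a {\em multiview variety}: the closure of the image of $\PP^r$ under a tuple of linear projections. Multiview varieties are multiplicity-free \cite{C,Li,CDG1}.

The constant $2$ is optimal (Remark~\ref{sharp}). When the hypothesis fails, $X$ is built from two smaller multiplicity-free varieties, either as their product or by one bilinear equation (Corollary~\ref{tri}). The method also shows that an arbitrary variety is a multiview variety as soon as a single interior multidegree equals $1$ (Corollary~\ref{one}).

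The closest earlier results that we know are the following. For $v=2$, Ramkumar and Sammartano \cite{RS} proved that the Hilbert schemes of Cartwright-Sturmfels ideals are smooth and irreducible. For $v\ge 3$ they can be reducible \cite{CS}. Aholt, Sturmfels and Thomas \cite{AST} and Lieblich and Van Meter \cite{LV} studied the component formed by the multiview threefolds in $(\PP^2)^v$. These results control the deformations of a given multiview variety, whereas here no parametrization is given in advance. Esterov and Gusev \cite{EG} classified the tuples of lattice polytopes of mixed volume one, which is the toric case of Corollary~\ref{EGcor}.

The proof constructs a curve of degree $(1,\dots,1)$ through two general points of $X$, and then straightens these curves by means of adjoint forms. The counting of curves is an instance of Mori's bend-and-break. The induction is modelled on connectivity arguments in matroid theory, and the statement on Seymour's decomposition of regular matroids \cite{Se}.

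\section{Multiplicity-free varieties}

Let $V_i$ be the dual of $S_{e_i}$. By a variety we mean an irreducible closed subvariety $X\subseteq\prod_{i\in E}\PP(V_i)$, and $r$ denotes its dimension. We write $T+j$ and $T-j$ for $T\cup\{j\}$ and $T\setminus\{j\}$. Set
$$\rho(T)=\dim X_T,\qquad \lambda(T)=\rho(T)+\rho(E\setminus T)-r .$$
The {\em rank function} $\rho$ is submodular, and $\lambda(T)$ is the codimension of $X$ in $X_T\times X_{E\setminus T}$. If $P$ is the ideal of $X$, then $\lambda(T)=\hgt P-\hgt(P\cap S_T)-\hgt(P\cap S_{E\setminus T})$.

\begin{defn}
The variety $X$ is {\em indecomposable} if $\lambda(T)\geq1$ for all $\emptyset\ne T\subsetneq E$. It is {\em thick} if $\lambda(T)\geq2$ for all such $T$.
\end{defn}

For $b\in\NN^v$ with $|b|=r$, the {\em multidegree} $d_b=d_b(X)$ is the number of points of $X$ on a product of general linear spaces of codimensions $b_1,\dots,b_v$. We call $b$ a {\em base} if $d_b>0$, and we call $X$ {\em multiplicity-free} if $d_b\le1$ for all $b$. We write $b(T)=\sum_{i\in T}b_i$. We use two known results.

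\begin{thm}\label{known}
Let $X$ be a variety.
\begin{enumerate}
\item {\rm\cite{CCLMZ}} A vector $b$ with $|b|=r$ is a base if and only if $b(T)\le\rho(T)$ for all $T$.
\item {\rm\cite{B}, \cite[Section 2]{CDG2}} $X$ is multiplicity-free if and only if its ideal is Cartwright-Sturmfels. In this case $X$ has rational singularities.
\end{enumerate}
\end{thm}

The conditions that we impose on points, subspaces and projections are constructible. Hence a condition that holds on a dense set holds for a general choice.

If $X^{\rm fib}$ is a general fiber of $X\to X_T$ and $b(T)=\rho(T)$, then
\begin{equation}\label{prod}
d_b(X)=d_{b|_T}(X_T)\cdot d_{b|_{E\setminus T}}(X^{\rm fib}).
\end{equation}
We always regard such a fiber as lying in the factors indexed by $E\setminus T$.

\begin{lemma}\label{ops}
Let $X$ be multiplicity-free. The following are irreducible and multiplicity-free.
\begin{enumerate}
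\item The projection $X_T$ and the general fiber of $X\to X_T$. The fiber has rank function $A\mapsto\rho(A\cup T)-\rho(T)$. In particular each $X_{\{i\}}$ is a linear space, and $X\to X_T$ is birational if $\rho(T)=r$.
\item If $\rho(\{j\})\ge 1$, the section of $X$ by a general hyperplane of $\PP(V_j)$. Its rank function is $T\mapsto\min\{\rho(T),\rho(T+j)-1\}$.
\item If $\rho(E-j)=r$, the image $X^{(m)}$ of $X$ under a general projection $\PP(V_j)\dashrightarrow\PP^m$. It is birational to $X$, with rank function $T\mapsto\min\{\rho(T),\rho(T-j)+m\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The multidegrees in (1) are at most $1$ by \eqref{prod}, and those in (2) and (3) are among the multidegrees of $X$. The components of a general fiber, or of a general linear section, are permuted transitively by monodromy. So they have the same multidegrees, and there is only one of them. The rank functions are obtained by counting dimensions of fibers; in (2) and (3) one uses the fibers of $X_{T+j}\to X_{T-j}$.
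\end{proof}

\begin{lemma}\label{fiber}
Let $X$ be multiplicity-free and assume that $X_{E-j}=X_A\times X_O$, where $E-j=A\sqcup O$. If $X$ is thick (respectively indecomposable), then so is the general fiber of $X\to X_O$.
\end{lemma}

\begin{proof}
Every partition of $A+j$ into two parts has a part $T\subseteq A$. Since $\rho(T\cup O)=\rho(T)+\rho(O)$, the value of $\lambda$ at $T$ for the fiber is
$$\rho(T)+\bigl(\rho(E\setminus T)-\rho(O)\bigr)-\bigl(r-\rho(O)\bigr)=\lambda(T).\qedhere$$
\end{proof}

The proof of the Main Theorem reduces to the following class of varieties.

\begin{defn}
A thick multiplicity-free variety is {\em planar} if $\dim V_j=3$ and $\rho(E-j)=r$ for all $j$. Two indices $i\neq j$ of a planar variety form a {\em series pair} if $\rho(E-i-j)=r-2$.
\end{defn}

If $X$ is planar, then $X_{\{j\}}=\PP(V_j)$ for all $j$. If $\{i,j\}$ is a series pair and $R=E-i-j$, then
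$$X_{E-j}=X_R\times\PP(V_i),\qquad X_{E-i}=X_R\times\PP(V_j).$$
If moreover $R\ne\emptyset$, then $\lambda(\{i,j\})\geq 2$ gives $\rho(\{i,j\})=4$.

\begin{lemma}\label{series}
Let $X$ be planar and assume that $X_{E-k}$ is decomposable for every $k$. If $X_{E-j}=X_B\times X_C$, where $E-j=B\sqcup C$ and $B,C\neq\emptyset$, then $C+j$ contains a series pair.
\end{lemma}

\begin{proof}
We use induction on $|C|$. Choose $a\in C$ and set $G=E-j-a$ and $\delta=r-\rho(G)\le2$. If $\delta=2$, which is the case when $|C|=1$, then $\{a,j\}$ is a series pair.

Assume $\delta\le1$. Write $X_{E-a}=X_{B'}\times X_{C'}$ with $j\in B'$ and $C'\neq\emptyset$, and let $T=B\cap C'$. The two splittings give $\rho(G)=\rho(T)+\rho(G\setminus T)$. Adding $a$ to $G\setminus T$ raises $\rho$ by $\rho(C)-\rho(C-a)=\delta$. Adding $j$ raises it by $\rho(B')-\rho(B'-j)=\delta$. By submodularity $\rho(E\setminus T)\le\rho(G\setminus T)+2\delta$, so
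$$\lambda(T)\le\rho(G)+2\delta-r=\delta\le1 .$$
Since $X$ is thick, $T=\emptyset$. Thus $C'\subseteq C-a$, and by induction $C'+a$ contains a series pair.
\end{proof}

\section{Lines and presentations}

In this section $v\geq2$, and the projections of $X$ to the single factors are not constant.

\begin{defn}
A {\em line} in $X$ is a curve $\PP^1\subseteq X$ that maps isomorphically onto a straight line of each $\PP(V_i)$. The variety $X$ is {\em line-connected} if two general points of $X$ lie on a line in $X$.

A {\em presentation} of $X$ is a subspace $W\subseteq\bigoplus V_i$ such that the projections $W\to V_i$ define a dominant rational map $\PP(W)\dashrightarrow X$. Two presentations are {\em equivalent} if they differ by rescaling the summands $V_i$. A variety with a presentation is a {\em multiview variety}.
\end{defn}

A multiview variety is line-connected, since a general straight line of $\PP(W)$ maps to a line in $X$.

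Let $p,q\in X$ with $p_i\neq q_i$ for all $i$, and fix representing vectors. The lines of $\prod\PP(V_i)$ through $p$ and $q$ are the curves
$$t\mapsto(p_i+tc_iq_i)_{i\in E},\qquad c\in(K^*)^v/K^*.$$

\begin{rmk}\label{general}
Let $H$ be a product of general linear spaces of positive dimensions. Assume that $X\cap H$ is irreducible, with non-constant projections to all factors. Then two general points $p,q\in X\cap H$ form a general pair of points of $X$. Indeed, the triples $(p,q,H)$ with $p,q\in X\cap H$ and $p_i\ne q_i$ for all $i$ form a bundle with irreducible fibers over an open subset of $X\times X$.
\end{rmk}

\begin{lemma}\label{finite}
If $X$ is indecomposable, then two general points of $X$ lie on only finitely many lines in $X$.
\end{lemma}

\begin{proof}
Let $p,q$ be general. For $\emptyset\neq T\subsetneq E$ the point $(p_T,q_{E\setminus T})$ is not in $X$, because $X\neq X_T\times X_{E\setminus T}$.

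The parameters $c$ of the lines in $X$ through $p,q$ form a closed subset of a torus. Suppose that it contains a curve. The function field of this curve has a discrete valuation $\nu$ for which the integers $\nu(c_i)$ are not all equal. Let $T$ be the set of indices where $\nu(c_i)$ takes its maximum $\mu$, and take $t$ in an extension field with $\nu(t)=\frac12-\mu$. The point $(p_i+tc_iq_i)_i$ of $X$ specializes to $(p_T,q_{E\setminus T})$, a contradiction.
\end{proof}

Let $W$ be a presentation of $X$. Then its image $W_T$ in $\bigoplus_{i\in T}V_i$ is a presentation of $X_T$. If the general fiber of $X\to X_O$ is irreducible, then the fiber over a general point $y$ is presented by the image in $\bigoplus_{k\notin O}V_k$ of
$$\{w\in W: w_k\in Ky_k\text{ for all }k\in O\}.$$
We call these presentations {\em induced}.

\begin{lemma}\label{pres}
\ 
\begin{enumerate}
\item If $X$ is indecomposable and $W$ is a presentation, then $\PP(W)\dashrightarrow X$ is birational. In particular $\dim W=r+1$.
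\item An indecomposable variety has finitely many presentations up to equivalence.
\item Let $W$ present $X$, let $T\cap O=\emptyset$, and let $X_T$ be indecomposable. If the general fiber of $X\to X_O$ is irreducible and dominates $X_T$, then $W$ and the induced presentation of the fiber induce the same presentation of $X_T$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The fiber through $w$ is open in the linear space $\PP(W\cap\bigoplus Kw_i)$. Suppose that the general fiber has positive dimension. Joining a fixed lift of $p$ to a varying lift of $q$ gives infinitely many lines through $p,q$, against Lemma~\ref{finite}.

(2) Let $\psi_W:X\dashrightarrow\PP(W)$ be the inverse map. For two presentations we have $\psi_{W'}=(\gamma_i\psi_{W,i})_i$, where the $\gamma_i$ are rational functions and $\gamma_1=1$. If all $\gamma_i$ are constant, then $W$ and $W'$ are equivalent. The parameters of the lines through $p,q$ given by $W$ and $W'$ differ by $\gamma(q)/\gamma(p)$. So inequivalent presentations give different lines through a general pair. By Lemma~\ref{finite} the number of such lines is bounded on a dense open subset of $X\times X$.

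(3) One of the two presentations contains the other, and they have the same dimension by (1).
\end{proof}

We need two facts on rational curves in a smooth projective variety $M$ of dimension $n$, see \cite[II.3.10 and II.1.7]{Ko}.
\begin{itemize}
\item[(R1)] If an irreducible family of rational curves joins two general points of $M$, then its general member $f$ satisfies $-K_M\cdot f\geq n+1$.
\item[(R2)] For $f:\PP^1\to M$, the space of maps that agree with $f$ at $0$ and $\infty$ has dimension at least $-K_M\cdot f-n$ at $f$.
\end{itemize}

The next proposition turns lines into a presentation.

\begin{prop}\label{straight}
Let $X$ be line-connected. Assume that for every $j\neq1$ there is a base $b$ such that $b\pm(e_1-e_j)$ are bases and $d_{b+e_i-e_k}\le1$ for all $i,k\in E$. Then $X$ has a presentation, which is unique up to equivalence.
\end{prop}

\begin{proof}
Fix $j\neq 1$ and the corresponding $b$. The sets $T$ with $b(T)=\rho(T)$ are closed under intersection. Let $U$ be the smallest one containing $1$. By Theorem~\ref{known} (1), $b+e_1-e_k$ is a base if and only if $k\in U$. Since $b\pm(e_1-e_j)$ are bases, $U$ is also the smallest such set containing $j$.

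Let $i\in\{1,j\}$ and $a=b|_U+e_i$, so that $|a|=\rho(U)+1$. By \eqref{prod}, $d_{a-e_k}(X_U)=1$ for every $k\in U$. Hence general projections $\PP(V_k)\dashrightarrow\PP^{a_k}$ map $X_U$ birationally onto a hypersurface $Z_i\subset\prod_{k\in U}\PP^{a_k}$ of degree $(1,\dots,1)$. By adjunction $\omega_{Z_i}=\OO(-a)$, and by Theorem~\ref{known} (2) the singularities of $Z_i$ are rational.

Let $M$ be a smooth projective model of $X_U$ with morphisms to $X_U$, $Z_1$ and $Z_j$. Let $D_k$ be the pull-back of the hyperplane class of $\PP(V_k)$. It exceeds the pull-back of the hyperplane class of $\PP^{a_k}$ by an effective divisor. Therefore there are nonzero sections
$$\sigma_i\in H^0\Bigl(M,\ K_M+\sum_{k\in U}b_kD_k+D_i\Bigr),\qquad i=1,j.$$
Their quotient $g_j=\sigma_1/\sigma_j$ is a rational section of $\OO(D_1-D_j)$, which we pull back to $X$.

Let $\ell$ be a general member of any irreducible family of lines joining general pairs of points of $X$. Its image in $X_U$ lifts to $M$, where $D_k\cdot\ell=1$ for all $k\in U$. By (R1) we have $-K_M\cdot\ell\geq\rho(U)+1$. So $\sigma_i$ restricts to a nonzero section of a line bundle of degree at most $0$ on $\ell$, and hence it has no zeros on $\ell$. It follows that $g_j$ has neither zeros nor poles on $\ell$.

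Let $x_i$ be the tautological section of $V_i\otimes\OO(D_i)$, and define
$$\psi:X\dashrightarrow\PP\Bigl(\bigoplus V_i\Bigr),\qquad x\mapsto(x_1,g_2x_2,\dots,g_vx_v).$$
On $\ell$ this map is given by regular sections of $\OO(D_1)|_\ell=\OO_{\PP^1}(1)$, so it maps $\ell$ onto a straight line. The closure of $\psi(X)$ thus contains the straight line joining two of its general points. It is therefore a linear space $\PP(W)$, and $W$ is a presentation of $X$.

The hypothesis on bases implies that $X$ is thick, so Lemma~\ref{pres} applies to any other presentation $W'$. Write $\psi_{W'}=(\gamma_i\psi_i)_i$ with $\gamma_1=1$. The $g_j$ were constructed independently of the family of lines, so we may take $\ell$ to be a general line coming from $W'$. Both $\psi$ and $\psi_{W'}$ are linear on $\ell$, with nowhere vanishing components. Hence each $\gamma_i$ is constant on $\ell$, and therefore on $X$.
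\end{proof}

\begin{cor}\label{lines}
A thick, multiplicity-free, line-connected variety has a presentation, which is unique up to equivalence.
\end{cor}

\begin{proof}
Let $\alpha=e_1-e_j$, and let $B$ be the polytope defined by the conditions in Theorem~\ref{known} (1). Its translates $B\pm\alpha$ are the base polytopes of the submodular functions $\rho\pm\alpha$. By Edmonds' intersection theorem \cite{Ed}, they have a common integer point provided that
$$(\rho+\alpha)(T)+(\rho-\alpha)(E\setminus T)\geq r\qquad\text{for all }T .$$
This condition reads $\lambda(T)+2\alpha(T)\geq0$, and it holds because $X$ is thick. A common integer point $b$ satisfies the hypothesis of Proposition~\ref{straight}.
\end{proof}

\section{The structure theorem}

We first treat the planar varieties all of whose projections $X_{E-j}$ are decomposable. The simplest ones have codimension two.

\begin{lemma}\label{HB}
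A planar variety with $r=2v-2$ is a multiview variety.
\end{lemma}

\begin{proof}
Here $X_{E-k}=(\PP^2)^{v-1}$ for all $k$, so every $b\le(2,\dots,2)$ with $|b|=r$ is a base. Let $P$ be the ideal of $X$. The ideal $\gin(P)$ is radical and Borel fixed, and it is equidimensional by \cite{KS}. Comparing multidegrees gives
$$\gin(P)=\bigcap_k(x_{k1},x_{k2})\ \cap\ \bigcap_{k<l}(x_{k1},x_{l1})=(m_0,m_1,\dots,m_v),$$
where $m_0=\prod_kx_{k1}$ and $m_k=m_0x_{k2}/x_{k1}$. Its syzygy module is free on the relations $x_{k2}m_0=x_{k1}m_k$. No cancellation of Betti numbers is possible, so $P$ has a resolution
$$0\to\bigoplus_{k}S(-\mathbf 1-e_k)\to S(-\mathbf 1)^{v+1}\to P\to0,\qquad \mathbf 1=(1,\dots,1).$$
By the Hilbert-Burch theorem there are linear maps $A_k:V_k\to K^{v+1}$ such that $X$ is the locus where $A_1x_1,\dots,A_vx_v$ are linearly dependent.

At a general point of $X$ no $v-1$ of these vectors are dependent. Otherwise, since $X_{E-k}=(\PP^2)^{v-1}$, they would be dependent everywhere. Hence the kernel of $(A_1,\dots,A_v):\bigoplus V_k\to K^{v+1}$ is a presentation of $X$.
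\end{proof}

\begin{prop}\label{hard}
Assume that all thick multiplicity-free varieties with fewer than $v$ factors are multiview varieties. Let $X$ be planar, with $v\geq3$, and assume that $X_{E-k}$ is decomposable for every $k$. Then $X$ is a multiview variety.
\end{prop}

\begin{proof}
We have $r=\rho(E-k)\le 2v-2$, and by Lemma~\ref{HB} we may assume $r<2v-2$. By Lemma~\ref{series} there is a series pair $\{i,j\}$. Set $R=E-i-j$ and $Y=X_R$. We write the points of $X$ as $(y,x,x')$, with $y\in Y$, $x\in\PP(V_i)$ and $x'\in\PP(V_j)$.

The general fiber of $X\to Y$ is a multiplicity-free surface dominating both planes. It is therefore the graph of a projective linear isomorphism $F(y):\PP(V_i)\to\PP(V_j)$.

Write $Y$ as a product of indecomposable varieties. Since $\dim Y=r-2<2|R|$, one of them, say $Y_C$, has $|C|\geq2$. The general fibers $X_x$ and $X_{x'}$ of $X$ over $\PP(V_i)$ and $\PP(V_j)$ are birational to $Y$, and they are thick by Lemma~\ref{fiber}. By assumption and Corollary~\ref{lines}, each of them has a unique presentation up to equivalence. By Lemma~\ref{pres} (2) there is a presentation $W$ of $Y_C$ which is induced, up to equivalence, by $X_x$ for all $x$ in a dense set.

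Use the birational map $Y_C\dashrightarrow\PP(W)$ to replace the factors in $C$ by the single factor $\PP(W)$. This gives a thick variety $X'$, birational to $X$ and with fewer factors. For $x$ in a dense set the fiber $X'_x$ is a multiview variety. We claim:
\begin{itemize}
\item[$(*)$] for general $x'$ the fiber $X'_{x'}$ is a multiview variety.
\end{itemize}

Granting $(*)$, we get $d_b(X')\le1$ whenever $b_i=2$ or $b_j=2$. Any other base of $X'$ has $b_i=b_j=1$, because $\dim Y=r-2$. For such a base $d_b(X')=d_{b+e_i-e_j}(X')$ by \eqref{prod}, as $F(y)$ is linear. Thus $X'$ is multiplicity-free, hence a multiview variety. Since $W\subseteq\bigoplus_{k\in C}V_k$, a presentation of $X'$ is also a presentation of $X$. It remains to prove $(*)$.

\smallskip
{\em Case 1: $O=R\setminus C$ is not empty.} The general fiber $X_o$ over $o\in X_O$ is thick by Lemma~\ref{fiber}, so it has a unique presentation. The same holds for the double fibers $X_{x,o}$ and $X_{x',o}$. All these fibers dominate $Y_C$. By uniqueness and Lemma~\ref{pres} (3), the five varieties
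$$X_x,\qquad X_{x,o},\qquad X_o,\qquad X_{x',o},\qquad X_{x'}$$
induce equivalent presentations of $Y_C$. So $X_{x'}$ induces $W$, which proves $(*)$.

\smallskip
{\em Case 2: $C=R$.} Represent $F$ by a $3\times3$ matrix of forms on $W$ without common factor. For general $x$ the entries of $Fx$ have no common factor, since such a factor would divide $\det F$, and $F$ does not vanish on any component of $\det F=0$. As $y\mapsto F(y)x$ is linear on $\PP(W)$ for a dense set of $x$, the matrix $F$ is a linear map $W\to\Hom(V_i,V_j)$.

If the entries of $\adj F$ have a non-constant common factor, then $y\mapsto F(y)^{-1}x'$ is linear too, and $(*)$ holds. So suppose that
$$\Sigma=\{w\in W:\ \operatorname{rank}F(w)\le1\}$$
has codimension at least $2$ in $W$. We derive a contradiction.

Since $X_{E-j}=\PP(V_i)\times Y$, Lemma~\ref{series} gives a series pair $\{k,k'\}\subseteq R+j$. It does not contain $j$, for otherwise a factor $\PP^2$ would split off $Y$. Set $N=R-k-k'$. Since $\rho(\{k,k'\})=4$ and $Y$ is indecomposable, $N\ne\emptyset$.

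Let $\Lambda$ be the kernel of $W\to V_k$. For general $z\in\PP(V_k)$ let $\Pi_z=\{w\in W:w_k\in Kz\}$. This subspace has codimension $2$ in $W$ and contains $\Lambda$ as a hyperplane. By Lemma~\ref{fiber} the fibers $X_z$, $X_{x,z}$ and $X_{x',z}$ are thick, and the fiber $Y_z$ is indecomposable. By uniqueness and Lemma~\ref{pres} (3), the varieties $X_{x,z}$, $X_z$ and $X_{x',z}$ induce equivalent presentations of $Y_z$.

The presentation of $X_{x,z}$ comes from that of $X_x$, so the first of these three is the isomorphic image of $\Pi_z$. From the third we conclude that $y\mapsto F(y)^{-1}x'$ is linear on $\PP(\Pi_z)$ for general $x'$. As above, this forces the entries of $\adj F|_{\Pi_z}$ to have a non-constant common factor. Thus $\Sigma$ contains a hypersurface of $\Pi_z$ for general $z$. The sets $\Pi_z\setminus\Lambda$ are disjoint and $z$ varies in a plane. Since $\Sigma$ has codimension at least $2$, this hypersurface must be $\Lambda$. Hence $\Lambda\subseteq\Sigma$.

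The thick variety $X_{x,z}$ dominates $\PP(V_j)$. So $F(\Pi_z)x=V_j$, and $\dim F(\Lambda)x\geq2$. The nonzero elements of a linear space of matrices of rank at most one have a common image or a common kernel. Therefore
$$F(\Lambda)\subseteq V_j\otimes u,\qquad\dim F(\Lambda)\geq2$$
for some linear form $u$ on $V_i$. In the same way the kernel $\Lambda'$ of $W\to V_{k'}$ satisfies $F(\Lambda')\subseteq V_j\otimes u'$ and $\dim F(\Lambda')\geq2$.

Since $\rho(\{k,k'\})=4$, we have $\dim W_{\{k,k'\}}\geq5$, that is, $\Lambda+\Lambda'$ has codimension at most $1$ in $W$. The forms $u,u'$ are not proportional, for otherwise $\Lambda+\Lambda'\subseteq\Sigma$. It follows that
$$F(\Lambda\cap\Lambda')=0\qquad\text{and}\qquad\dim F(W)\geq4 .$$
Moreover $\Lambda+\Lambda'\neq W$, because $F$ has rank at most $2$ on $\Lambda+\Lambda'$. So $\dim W_{\{k,k'\}}=5$, and $\PP(W_{\{k,k'\}})\dashrightarrow\PP(V_k)\times\PP(V_{k'})$ is birational. As $F$ factors through $W_{\{k,k'\}}$, the transformation $F(y)$ is a rational function of $(y_k,y_{k'})$. Consequently $\rho(\{i,j,k,k'\})\le6$.

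Thickness now gives $\rho(N)\geq r-4$. Equality holds, since $\rho(N)+2=\rho(N+k)\le\rho(R)=r-2$. Hence
$$\rho(N+i)=r-2=\rho(E-k-k')=\rho(N+i+j).$$
By Lemma~\ref{ops} (1), $x'=F(y)x$ is a rational function of $(y_N,x)$. So $F(y)$ is also a rational function of $y_N$. By submodularity of transcendence degree, the image of $y\mapsto F(y)$ has dimension at most
$$\rho(\{k,k'\})+\rho(N)-\rho(R)=4+(r-4)-(r-2)=2.$$
But this image is dense in $\PP(F(W))$, which has dimension at least $3$. This contradiction proves $(*)$.
\end{proof}

\begin{thm}\label{geom}
Every thick multiplicity-free variety is a multiview variety.
\end{thm}

\begin{proof}
We use induction on $v$ and, for fixed $v$, on $\sum\dim V_i$. For $v=1$ the variety is linear. Let $v\geq2$. By Lemma~\ref{ops} (1) we may assume that $X_{\{i\}}=\PP(V_i)$ for all $i$, and then $\dim\PP(V_i)\geq\lambda(\{i\})\geq2$. By Corollary~\ref{lines} it suffices to find a presentation of $X$ or to show that $X$ is line-connected.

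\smallskip
{\em Step 1: $\rho(E-j)<r$ for some $j$.} By submodularity $\rho(T+j)>\rho(T)$ whenever $j\notin T$. By Lemma~\ref{ops} (2), the section of $X$ by a general hyperplane of $\PP(V_j)$ has the same function $\lambda$ as $X$. It is line-connected by induction, and so is $X$ by Remark~\ref{general}.

From now on $\rho(E-j)=r$ for all $j$, so that each map $X\to X_{E-j}$ is birational.

\smallskip
{\em Step 2: $\dim\PP(V_j)\geq3$ for some $j$.} For $j\in T\subsetneq E$ we have $\rho(T-j)+\rho(E\setminus T)\geq\rho(E-j)=r$. By Lemma~\ref{ops} (3), the value of $\lambda$ at $T$ for $X^{(m)}$ is at least $\min\{2,m\}$. So $X^{(1)}$ is indecomposable and $X^{(2)}$ is thick.

Let $f_0,f_1\in V_j^*$ be general forms defining $X^{(1)}$, and let $p,q\in X$ be general. For general $f\in V_j^*$, the variety $X^{(2)}$ defined by $f_0,f_1,f$ contains, by induction, a line through the images of $p$ and $q$. This line projects to a line in $X^{(1)}$. By Lemma~\ref{finite}, one and the same line of $X^{(1)}$ arises for a dense set of forms $f$. Let $\ell$ be its strict transform in $X$. For all $f$ in that dense set, and hence for all $f\in V_j^*$, the restriction $f|_\ell$ is a linear combination of $f_0|_\ell$ and $f_1|_\ell$. So $\ell$ is a line in $X$ through $p$ and $q$.

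From now on $X$ is planar. If $v=2$, then Lemma~\ref{HB} applies. Assume $v\geq3$. For every partition $E-j=A\sqcup B$ with $A,B\ne\emptyset$, submodularity gives
\begin{equation}\label{cut}
\rho(A+j)+\rho(B+j)\geq r+2 .
\end{equation}

\smallskip
{\em Step 3: equality holds in \eqref{cut} for some $j,A,B$.} For $\emptyset\neq T\subseteq A$ we have
$$\rho(E\setminus T)\le\rho((A+j)\setminus T)+\rho(B+j)-2=\rho((A+j)\setminus T)+r-\rho(A+j).$$
So the value of $\lambda$ at $T$ for $X_{A+j}$ is at least $\lambda(T)$. Hence $X_{A+j}$ is thick, and likewise $X_{B+j}$. By induction they have presentations $W'$ and $W''$.

The fiber product $W=W'\times_{V_j}W''$ has dimension $r+1$ by Lemma~\ref{pres} (1). A general point of $X$ lifts to $W'$ and to $W''$, and after rescaling the two lifts agree in $V_j$. So $X$ is contained in the closure of the image of $\PP(W)$. By dimension they are equal.

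\smallskip
{\em Step 4: all inequalities \eqref{cut} are strict, and $X_{E-j}$ is indecomposable for some $j$.} Let $X^h$ be the section of $X$ by a general straight line $h\subset\PP(V_j)$. It is birational to its projection $(X^h)_{E-j}$. By Lemma~\ref{ops} (2), the value of $\lambda$ for this projection at a partition $E-j=A\sqcup B$ is the minimum of
$$\rho(A)+\rho(B)-r+1,\qquad\lambda(A),\qquad\lambda(B),\qquad\rho(A+j)+\rho(B+j)-r-1 .$$
All four numbers are at least $2$. By induction $(X^h)_{E-j}$ is line-connected.

Let $M\to X$ be a resolution of singularities, and let $D\subset M$ be the preimage of $h$. It is smooth and birational to $X^h$. A line of $(X^h)_{E-j}$ through two general points lifts to a map $f:\PP^1\to D$, with $f(0)=p$ and $f(\infty)=q$. By Remark~\ref{general}, $(p,q)$ is a general pair of points of $X$. Let $d=D\cdot f\geq1$ be the degree of $f$ over $\PP(V_j)$. By adjunction and (R1),
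$$-K_M\cdot f=-K_D\cdot f+d\geq r+d .$$
By (R2), $f$ moves in a family of dimension at least $d$ of maps $\PP^1\to M$ that send $0$ to $p$ and $\infty$ to $q$.

These maps have degree one over every factor other than the $j$-th. They therefore project to parametrized lines in $X_{E-j}$ through the images of $p$ and $q$. They are determined by their projections, since $M\to X_{E-j}$ is an isomorphism near $p$. By Lemma~\ref{finite} there are finitely many such lines, each with a one-dimensional set of parametrizations. Hence $d=1$, and $f$ is a line in $X$.

\smallskip
{\em Step 5.} In the remaining case $X_{E-j}$ is decomposable for every $j$, and Proposition~\ref{hard} applies.
\end{proof}

We can now deduce the algebraic statement.

\begin{proof}[Proof of the Main Theorem]
The case $v=1$ is clear, since $P$ is then generated by linear forms. Let $v\ge2$. The variety $X$ defined by $P$ is thick and multiplicity-free. By Theorem~\ref{geom}, Corollary~\ref{lines} and Lemma~\ref{pres}, it has a presentation $W$ of dimension $r+1$, unique up to equivalence. Taking $\ell_{ij}=x_{ij}|_W$ gives (1).

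Part (2) follows, because $I_2(Z)$ is the kernel of the map $z_{ia}\mapsto t_iy_a$.

For (3), let $A$ be the matrix whose $i$-th row is the class of $x_i\in V_i$ in $(\bigoplus V_k)/W$. This quotient has dimension $\hgt P+v-1$. Since $\PP(W)\dashrightarrow X$ is birational, at a general point of $X$ the rows of $A$ satisfy a unique relation up to scalars, and all its coefficients are nonzero. So any $v-1$ rows are independent in a neighborhood of that point. In this neighborhood the rows are dependent only at points in the image of $\PP(W)$. Hence $X$ is a component of the zero locus of the maximal minors of $A$.
\end{proof}

\begin{rmk}\label{sharp}
The form $x_{11}x_{21}+x_{12}x_{22}+x_{13}x_{23}$ defines a multiplicity-free threefold in $\PP^2\times\PP^2$ with $\lambda(\{1\})=1$. If it had a presentation $W$, then $\dim W=4$. As in the proof of (3), its equation would be a row graded $2\times2$ determinant, hence a bilinear form of rank at most $2$. So the constant $2$ in the Main Theorem cannot be lowered.
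\end{rmk}

The next corollary describes what happens when $X$ is not thick.

\begin{cor}\label{tri}
A multiplicity-free variety $X$ satisfies at least one of the following.
\begin{enumerate}
\item $X=X_T\times X_{E\setminus T}$ for some $\emptyset\ne T\subsetneq E$.
\item For some $\emptyset\ne T\subsetneq E$, $X$ is a divisor in $X_T\times X_{E\setminus T}$, given on a dense open subset by an equation $\sum_{s=0}^mf_sg_s=0$. Here $f:X_T\dashrightarrow\PP^m$ and $g:X_{E\setminus T}\dashrightarrow\PP^m$ have degree at most one on the curves cut out by general products of linear spaces.
\item $X$ is a multiview variety.
\end{enumerate}
In (1) and (2) both factors are again multiplicity-free.
\end{cor}

\begin{proof}
By Theorem~\ref{geom} we only need to consider the case $\lambda(T)=1$. The varieties $X_T$ and $X_{E\setminus T}$ have a multidegree equal to $1$, so they are rational. In birational affine coordinates $X$ is defined by an irreducible polynomial. Write it as $\sum f_sg_s$, with the $f_s$ linearly independent and the $g_s$ linearly independent.

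Let $\Gamma\subseteq X_T$ be a curve cut out by general linear spaces, and let $y\in X_{E\setminus T}$ be general. The degree of $f$ on $\Gamma$ is the number of points of $X$ on $\Gamma\times\{y\}$. This number is a multidegree of $X$. The argument for $g$ is the same.
\end{proof}

The following consequence does not assume that $X$ is multiplicity-free.

\begin{cor}\label{one}
Let $X$ be any variety with $v\geq2$. Assume that $d_b=1$ for one base $b$ with $b(T)<\rho(T)$ for all $\emptyset\neq T\subsetneq E$. Then $X$ is a multiview variety. In particular its ideal is Cartwright-Sturmfels.
\end{cor}

\begin{proof}
All the vectors $b+e_i-e_k$ are bases. The Khovanskii-Teissier inequality \cite[Section 1.6]{Laz}
$$d_{b+e_i-e_k}\,d_{b-e_i+e_k}\le d_b^2$$
shows that they all have multidegree $1$. So the section of $X$ by general linear spaces of codimensions $b-e_1$ is a curve of degree one over every factor. It is irreducible by monodromy, hence a line. Since $b_k<\dim\PP(V_k)$ for all $k$, Remark~\ref{general} shows that $X$ is line-connected. Now apply Proposition~\ref{straight}.
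\end{proof}

\begin{cor}\label{EGcor}
Let $M$ be an irreducible algebraic variety of dimension $r\geq2$, and let $L_1,\dots,L_r\subset K(M)$ be nonzero finite dimensional subspaces. Assume that, for $0<k<r$, any $k$ of them define a rational map whose image has dimension greater than $k$. Assume also that a general system $f_1=\dots=f_r=0$ with $f_i\in L_i$ has exactly one solution outside the poles and base loci. Then there are $u_1,\dots,u_r$ with $K(M)=K(u_1,\dots,u_r)$, and nonzero $h_i\in K(M)$, such that
$$h_iL_i\subseteq\langle1,u_1,\dots,u_r\rangle\qquad\text{for all }i .$$
\end{cor}

\begin{proof}
Let $X$ be the closure of the image of $M$ in $\prod\PP(L_i^*)$, and let $b=(1,\dots,1)$. The number of solutions is $\deg(M\dashrightarrow X)\cdot d_b(X)$, so both factors equal $1$. By Corollary~\ref{one} and Lemma~\ref{pres} (1), $M$ is birational to a projective space on which each $L_i$ defines a linear projection.
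\end{proof}

\begin{rmk}
For $v\geq3$ the generic multiview threefold in $(\PP^2)^v$ has $\rho(T)=\min\{2|T|,3\}$, so it is thick. Hence every prime ideal on the Hilbert scheme of \cite{AST} is the ideal of a multiview variety.
\end{rmk}

Two questions are not settled here. We use characteristic zero for resolution of singularities, for Bertini's theorem and for (R1), and we do not know whether Theorem~\ref{geom} holds in positive characteristic. Moreover, a subvariety of $(\PP^1)^v$ with $v\ge2$ is never thick. A finer classification of these varieties would require a description of the maps $f$ and $g$ that can occur in Corollary~\ref{tri} (2).

\end{document}
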